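\documentclass[10pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{titlesec}
\titleformat{\section}{\normalfont\large\bfseries}{\thesection.}{0.5em}{}
\newcommand{\addperiod}[1]{#1.}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{0.4em}{\addperiod}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title{\Large\bf Absorption of moving energy by a rotating horizon\\
and mode instability of Kerr--anti-de Sitter black holes\\
beyond the Hawking--Reall bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Kerr--anti-de Sitter black holes that violate the Hawking--Reall bound
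have long been expected to be unstable. We prove that every
subextremal black hole of this kind has infinitely many exponentially
growing modes. This holds for the Teukolsky equations of gravitational
and electromagnetic perturbations, and for the Klein--Gordon equation
with any admissible mass. We also determine the growth rates to
leading exponential order. The same method shows that the
Klein--Gordon equation on a rotating subextremal Kerr black hole has
growing modes for every positive mass. The proofs use the moving
energy, that is, the energy relative to the frame that rotates with the
horizon. The horizon can only absorb it, and there are trapped waves
for which it is negative.

\vskip3mm
{\scriptsize\noindent
{\bf Keywords:} Moving energy, Superradiant instability, Kerr--anti-de
Sitter spacetime, Teukolsky equations, Klein--Gordon equation.
\vskip1mm\noindent
{\bf MSC:} 83C57, 35B35, 34E20, 35P25}
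\end{abstract}

\section{Introduction}

A rotating body that absorbs waves can also amplify them \cite{Zel}. If
the body is a black hole and a mirror sends the waves back, exponential
growth should result \cite{PT}. Two such mirrors arise naturally. One
is the conformal boundary of a Kerr--anti-de Sitter (Kerr--AdS)
spacetime. Hawking and Reall \cite{HR} argued for stability when the
angular velocity $\Omega$ of the horizon is less than $1$, in units of
the AdS radius. All black holes with $\Omega>1$ are expected to be
unstable, in particular under gravitational perturbations; see
\cite{CD,KLR,CDHLS} for asymptotic and numerical evidence. The other
mirror is the mass of the field. Since the 1970s, every rotating Kerr
black hole has been expected to be unstable to a scalar field of any
positive mass \cite{DDR,ZE,Det}. In this paper we prove both
statements, for subextremal black holes and at the level of mode
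solutions.

The growing modes constructed so far, as far as we know, are scalar
and require a tuning of parameters. Shlapentokh-Rothman \cite{SR} found
them on Kerr for an open set of masses, and Dold \cite{Dold} did the
same on Kerr--AdS. For gravitational perturbations, Green, Hollands,
Ishibashi and Wald \cite{GHIW} showed that certain solutions cannot
settle down when $\Omega>1$, but their argument does not give growth.
We know of no earlier proof that the Teukolsky equations have a growing
mode on any Kerr--AdS spacetime.

Our guide is an idea of Fass\`o and Sansonetto \cite{FS} about bodies
that roll on a rotating surface. Such a body exchanges both energy $E$
and angular momentum $J$ with the surface. In the frame in which the
surface is at rest, however, the constraint does no work, and the {\it
moving energy} $E-\Omega J$ is conserved. A horizon is a rotating
surface that absorbs, so conservation is replaced by monotonicity. For
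black holes this law is classical, and it underlies \cite{HR,GHIW}. We
use it to locate complex frequencies. The frequencies in question are
exponentially close to the real axis, and no finite asymptotic
expansion can tell on which side they lie. The exact sign of the flux
of moving energy decides this, and then leading order asymptotics are
all that is needed.

Section 2 recalls the equations. In Section 3 we compute the flux for
spins $0$, $1$ and $2$ (Theorem \ref{flux}) and show how its sign
determines growth. Section 4 treats Kerr--AdS (Theorem \ref{ads}) and
Section 5 treats massive fields on Kerr (Theorem \ref{kerr}).

Standard facts on linear differential equations and on perturbation of
eigenvalues are used as in \cite{Olver,Kato}. The letter $C$ denotes
positive constants that do not depend on the azimuthal number $m$.

\section{Mode solutions on rotating black holes}

\subsection{The spacetimes}
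Let $k=1$ for Kerr--AdS, with cosmological constant $-3$, and $k=0$ for
Kerr. Fix $M>0$ and $a\ge0$ such that $\Xi:=1-ka^2>0$, and put
$$
 \Delta=(r^2+a^2)(1+kr^2)-2Mr,\qquad
 \Delta_\theta=1-ka^2\cos^2\theta,\qquad
 \Sigma=r^2+a^2\cos^2\theta .
$$
In coordinates that do not rotate at infinity the metric is
\begin{align*}
 \Sigma\Big(\frac{dr^2}{\Delta}+\frac{d\theta^2}{\Delta_\theta}\Big)
 &-\frac{\Delta}{\Xi^2\Sigma}\big(\Delta_\theta\,dt-a\sin^2\theta\,d\varphi\big)^2\\
 &+\frac{\Delta_\theta\sin^2\theta}{\Xi^2\Sigma}
   \big(a(1+kr^2)\,dt-(r^2+a^2)\,d\varphi\big)^2 .
\end{align*}
We always assume that the black hole is {\it subextremal}: the largest
real root $r_+$ of $\Delta$ is positive and
$\Delta'_+:=\Delta'(r_+)>0$. The horizon $r=r_+$ is generated by the
Killing field
$$
 X=\partial_t+\Omega\,\partial_\varphi,\qquad
 \Omega=\frac{a(1+kr_+^2)}{r_+^2+a^2}.
$$
For $k=1$, the Hawking--Reall bound is violated when $\Omega>1$, or
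equivalently $r_+^2<a$.

\subsection{The separated equations}
We consider fields of spin $s\in\{0,1,2\}$. For $s=0$ the field solves
$\Box\psi=\mu^2\psi$, and we set $b=\mu^2+2k$. For $s=1,2$ the two
extreme components of the Maxwell field, or of the linearized
curvature, solve the Teukolsky equations of spin $\pm s$, and we set
$b=0$.

All these equations separate \cite{CM,DS,GH}. For a dependence
$e^{-i\omega t+im\varphi}$, with $\omega\in\mathbb C$ and
$m\in\mathbb Z$, write $c=\cos\theta$ and
\begin{gather*}
 K=(r^2+a^2)\,\omega-am(1+kr^2),\\
 h=m(1-ka^2c^2)-a\omega(1-c^2),\qquad Q=(1-c^2)(1-ka^2c^2).
\end{gather*}
The angular equation, with separation constant $\Lambda$, is
\begin{equation}\label{ang}
 -(QS')'+\Big[\frac{(h-sQ'/2)^2}{Q}+2sh'-\frac{2s^2+1}{6}\,Q''+ba^2c^2\Big]S
 =\Lambda S .
\end{equation}
The radial equations, indexed by $j=\pm s$, are
\begin{equation}\label{rad}
 (\Delta P_j')'+\Big[\frac{(K-ij\Delta'/2)^2}{\Delta}+2ijK'
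 +\frac{2j^2+1}{6}\,\Delta''-br^2-\Lambda\Big]P_j=0 .
\end{equation}
Teukolsky's radial function is $\Delta^{-j/2}P_j$. Up to the usual
weights, the component of spin $s$ is $e^{-i\omega t+im\varphi}SP_s$,
and the complex conjugate of the component of spin $-s$ is
$e^{-i\omega t+im\varphi}SP_{-s}$.

\subsection{Boundary conditions}
The function $S$ is {\it regular} if it is
$(1-c)^{|m+s|/2}(1+c)^{|m-s|/2}$ times a function analytic on $[-1,1]$.
At the horizon, (\ref{rad}) has a regular singular point with exponents
$\pm(j/2+i\sigma)$, where
\begin{equation}\label{sigma}
 \sigma=\frac{K(r_+)}{\Delta'_+}=\frac{r_+^2+a^2}{\Delta'_+}\,(\omega-m\Omega).
\end{equation}
The field extends smoothly to the future horizon if $P_j$ is {\it
ingoing}, that is,
\begin{equation}\label{in}
 P_j=(r-r_+)^{-j/2-i\sigma}f(r)\quad\text{with $f$ analytic at $r_+$.}
\end{equation}
If $2i\sigma\notin\mathbb Z$ there is a unique such solution with
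$f(r_+)=1$. We call it the {\it normalized} ingoing solution. It is
holomorphic in $\omega$ and $\Lambda$.

As $r\to\infty$ we impose one of the following conditions.
\begin{itemize}
\item[(B1)] For $k=1$ and $s=1,2$:
$$
 r(P_s-P_{-s})\to0,\qquad r^2\frac{d}{dr}\big(rP_s+rP_{-s}\big)\to0 .
$$
For $s=2$ these are the conditions obtained by fixing the conformal
class of the metric at infinity \cite{GH}. For $s=1$ they hold at a
perfectly conducting boundary.

\item[(B2)] For $k=1$, $s=0$ and $\mu^2=\nu^2-\frac94$ with $\nu>-1$:
$$
 P_0=\mathrm{const}\cdot r^{-3/2-\nu}\big(1+O(r^{-2})\big).
$$
The values $\nu\ge0$ give the Dirichlet condition for all masses
allowed by the Breitenlohner--Freedman bound $\mu^2\ge-\frac94$. The
values $-1<\nu<0$ give the Neumann condition. Note that
$b=\nu^2-\frac14$.

\item[(B3)] For $k=0$, $s=0$ and $\mu>0$: $P_0$ and $P_0'$ decay
exponentially.
\end{itemize}

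\begin{definition}
A {\rm mode} with frequency $\omega$ and azimuthal number $m$ consists
of a nonzero regular solution of (\ref{ang}) and of nonzero ingoing
solutions $P_{\pm s}$ of (\ref{rad}), with the same $\Lambda$, that
satisfy the condition at infinity. It is {\rm growing} if
$\Im\omega>0$.
\end{definition}

\section{Absorption of moving energy}

\subsection{Example}
The mechanism is easiest to see for a scalar field $\psi$. Its energy
$E$ and angular momentum $J$ flow into the horizon with densities
$$
 \Re\big(\overline{X\psi}\,\partial_t\psi\big),\qquad
 -\Re\big(\overline{X\psi}\,\partial_\varphi\psi\big).
$$
Neither has a sign. In the coordinates $(t,\varphi-\Omega t)$ the
horizon is at rest, the equation is still time-independent, and time
translation is generated by $X$. The corresponding energy is the moving
energy $E-\Omega J$, and its flux density is $|X\psi|^2\ge0$.

Consider now a wave of nearly real frequency $\omega>0$ that is trapped
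far from the black hole. It has $J/E\approx m/\omega$, so its moving
energy is negative if $\omega<m\Omega$. Leakage into the horizon makes
this energy more negative, and the amplitude should therefore increase.
The rest of this section provides the tools that turn this picture into
a proof.

\subsection{The flux for arbitrary spin}
For $s\ne0$ the coefficients of (\ref{rad}) are complex even at real
frequencies. Following Teukolsky and Press \cite{TP}, we form the flux
by pairing the two equations through the Teukolsky--Starobinsky
operator
$$
 T=\Delta^{s/2}(i\cD)^{2s}\Delta^{s/2},\qquad
 \cD=\frac d{dr}-\frac{iK}{\Delta}.
$$
For $s=0$, $T$ is the identity. The next fact is known \cite{TP,DS,GH}.
We include its proof to fix the signs.

\begin{proposition}\label{TS}
$T$ maps solutions of (\ref{rad}) with $j=-s$ to solutions with $j=s$.
If $P_{-s}$ is the normalized ingoing solution, then $TP_{-s}$ has the
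form (\ref{in}) with
\begin{equation}\label{lead}
 f(r_+)=(-\Delta'_+)^s\prod_{l=1-s}^{s}(l-2i\sigma).
\end{equation}
\end{proposition}

\begin{proof}
Let $s\neq0$, so that $b=0$. The substitution
$P_j=\Delta^{j/2}e^{i\int K/\Delta}g$ turns (\ref{rad}) into $E_jg=0$,
where
$$
 E_j=\Delta\partial_r^2+\big((1+j)\Delta'+2iK\big)\partial_r
 +i(2j+1)K'+\tfrac16(j+1)(2j+1)\Delta''-\Lambda .
$$
It turns $T$ into $(-1)^s\partial_r^n$ with $n=2s$. We expand
$\partial_r^nE_{-s}g$ by Leibniz' rule, using $\deg\Delta\le4$ and
$\deg K\le2$. The terms in $g^{(n+2)}$, $g^{(n+1)}$ and $g^{(n)}$ add
up to $E_sg^{(n)}$. The remaining terms are $iK''g^{(n-1)}$,
$\Delta'''g^{(n-1)}$ and $\Delta''''g^{(n-2)}$, with respective
coefficients
\begin{gather*}
 n(n-1)+n(1-n),\qquad
 n(n-1)(n-2)\big(\tfrac16-\tfrac14+\tfrac1{12}\big),\\
 n(n-1)(n-2)\big(\tfrac{n-3}{24}-\tfrac{n-2}{12}+\tfrac{n-1}{24}\big).
\end{gather*}
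All three vanish. Finally, $\cD$ maps $(r-r_+)^{l-i\sigma}$ times an
analytic function to $(r-r_+)^{l-1-i\sigma}$ times an analytic
function, and multiplies the leading coefficient by $l-2i\sigma$. This
gives (\ref{lead}).
\end{proof}

If $\omega$ and $\Lambda$ are real, then $\overline{P_{-s}}$ solves
(\ref{rad}) with $j=s$. The Wronskian in the next definition is
therefore independent of $r$.

\begin{definition}
Let $\omega\ne m\Omega$ and $\Lambda$ be real. Let $P_{-s}$ be the
normalized ingoing solution, $P_s=TP_{-s}$, and
$$
 W=\Delta\big(\overline{P_{-s}}\,P_s'-P_s\,\overline{P_{-s}'}\big).
$$
The {\rm flux of moving energy} is $i(\omega-m\Omega)W$.
\end{definition}

For $s=0$ this is a positive multiple of the flux of Section 3.1.

\begin{theorem}\label{flux}
The flux of moving energy is strictly positive. More precisely,
\begin{equation}\label{W}
 iW=2\sigma\,(\Delta'_+)^{s+1}\prod_{l=1}^s(l^2+4\sigma^2),
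\end{equation}
and this has the sign of $\omega-m\Omega$.
\end{theorem}

\begin{proof}
At $r_+$ the functions $\overline{P_{-s}}$ and $P_s$ have exponents
$s/2+i\sigma$ and $-s/2-i\sigma$. Letting $r\to r_+$ and using
(\ref{lead}) we find
$$
 W=(-1)^s(\Delta'_+)^{s+1}\prod_{l=-s}^s(l-2i\sigma).
$$
Pairing the factors $l$ and $-l$ gives (\ref{W}). The sign follows from
(\ref{sigma}).
\end{proof}

\subsection{From the horizon into the barrier}
From now on $m\to+\infty$. The quantities $\omega$ and $\Lambda$ depend
holomorphically on a parameter $z$ in a closed disc $B$ with real
center $z_*$, and all estimates are uniform in $z\in B$. We assume:
\begin{itemize}
\item[(H1)] $K=m\kappa+O(1)$, coefficientwise, and
$\Lambda=m^2\lambda+O(m)$. Here $\lambda$ is real, $\kappa$ is a real
polynomial with $\kappa(r_+)\neq0$, and neither depends on $m$ or $z$.
\item[(H2)] $\lambda\Delta-\kappa^2=\Xi^2r(r-r_0)$ for some real $r_0$.
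\end{itemize}
Evaluating (H2) at $r_+$ shows that $r_0>r_+$. We write
$p=\Xi\sqrt{r(r-r_0)}$, with $p>0$ for $r>r_0$. By (H1),
$|\Re\sigma|\to\infty$, so the normalized ingoing solutions exist for
large $m$. They oscillate for $r<r_0$. We show that they grow beyond
$r_0$, using the classical device of a progressive path in the complex
plane \cite{Olver}.

\begin{proposition}\label{barrier}
Assume (H1) and (H2), and fix $r_2>r_0$. For large $m$, the normalized
ingoing solution $P=P_j$ does not vanish at $r_2$, and
$$
 \frac{P'}{P}(r_2)=m\,\frac{p(r_2)}{\Delta(r_2)}+O(1),\qquad
 \log|P(r_2)|=m\int_{r_0}^{r_2}\frac p\Delta\,dr+O(1).
$$
\end{proposition}

\begin{proof}
In terms of $w=\Delta P'/(mP)$, equation (\ref{rad}) reads
$\Delta w'/m=p^2-w^2+O(1/m)$, where the error is a polynomial in $r$.
For any holomorphic branch of $p$, the difference $q=w-p$ satisfies
\begin{equation}\label{ric}
 \frac\Delta m\,q'+2pq=-q^2+O(1/m),
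\end{equation}
with an error term that does not involve $q$.

{\it Near the horizon.} Take the branch with $p(r_+)=-i\kappa(r_+)$.
Write $\xi=r-r_+$, $\Delta=\xi\Delta_1$ and $\beta=2p(r_+)/\Delta'_+$.
The number $\beta$ is purely imaginary and nonzero. Equation
(\ref{ric}) becomes
$$
 \frac\xi m\,q'+\beta q=\Big(\beta-\frac{2p}{\Delta_1}\Big)q
 +\frac{O(1/m)-q^2}{\Delta_1}.
$$
We solve it in the Banach algebra of series $\sum q_n\xi^n$ with norm
$\sum|q_n|\delta^n$. The operator on the left multiplies $q_n$ by
$n/m+\beta$, so its inverse has norm at most $1/|\beta|$. Fix $\delta$
so small that $p$, $p'$ and $1/\Delta_1$ lie in the algebra and
$\|\beta-2p/\Delta_1\|\le|\beta|/2$. For large $m$ the contraction
principle gives a solution with $\|q\|=O(1/m)$.

The function $\exp(m\int w/\Delta)$ then solves (\ref{rad}). It equals
$\xi^\rho$ times a nonvanishing analytic function, where
$\rho=mw(r_+)/\Delta'_+=-i\sigma+O(1)$. Since $|\sigma|\to\infty$, of
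the two exponents $\rho$ must be the ingoing one. Hence this function
is a multiple of $P$. Fix $r_1$ with $r_+<r_1<\min(r_++\delta,r_0)$.
Since $p$ is imaginary on $[r_+,r_1]$ and $\|q\|=O(1/m)$,
$$
 \log|P(r_1)|=\Re\rho\,\log(r_1-r_+)
 +\int_{r_+}^{r_1}\Re\Big(\frac{mw}\Delta-\frac\rho\xi\Big)dr=O(1).
$$

{\it Around the turning point.} Suppose $\kappa(r_+)<0$, so that
$p(r_1)$ is positive imaginary. In the other case the path below is
replaced by its complex conjugate. Since $r_0$ is a simple zero of
$p^2$, there is a real analytic function $\zeta$ on $(r_+,\infty)$ with
$$
 \zeta(r_0)=0,\qquad \zeta'>0,\qquad \zeta\,\zeta'^2=p^2/\Delta^2 .
$$
Its inverse extends conformally to a convex neighborhood of
$[\zeta(r_1),\zeta(r_2)]$, whose image contains no zero of $\Delta$.
Where $\Im\zeta>0$ our branch of $p$ continues as
$\Delta\zeta'\zeta^{1/2}$, with the principal square root. It is thus
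positive when it reaches $r_2$.

Let $\Gamma$ be the path in the $r$-plane that corresponds to the
straight segment from $\zeta(r_1)+i\eta$ to $\zeta(r_2)$. We fix
$\eta>0$ so small that the vertical segment from $\zeta(r_1)$ to
$\zeta(r_1)+i\eta$ corresponds to points with $|\xi|<\delta$. Denote
derivatives along $\Gamma$ by a dot. Then
$\arg\zeta^{1/2}\in[0,\pi/2)$ and $\arg\dot\zeta\in(-\pi/2,0)$, so
$$
 \Re(p\,\dot r/\Delta)=\Re(\zeta^{1/2}\dot\zeta)\ge c_0>0
$$
on $\Gamma$. By (\ref{ric}), the derivative of $|q|$ along $\Gamma$ is
at most $-2c_0m|q|+Cm|q|^2+C$. Therefore the bound $q=O(1/m)$ persists
up to $r_2$, and in particular $P$ has no zero on $\Gamma$. This proves
the first formula. Integrating $P'/P=mp/\Delta+O(1)$ along the vertical
segment and $\Gamma$ gives
$$
 \log|P(r_2)|-\log|P(r_1)|=\tfrac23\,m\,\zeta(r_2)^{3/2}+O(1),
$$
which is the second.
\end{proof}

\subsection{From the sign of the flux to growth}
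Behind the barrier we will find a potential well that is modelled by
\begin{equation}\label{osc}
 U''=\big(y^2+1-2z+b_0\,y^{-2}\big)U,
\end{equation}
with $b_0$ real. We work on $\mathcal J=(0,\infty)$, or on
$\mathcal J=[0,\infty)$ if $b_0=0$. This equation reduces to
Whittaker's. It has a nonzero solution $U_z$, entire in $z$ and real
for real $z$, that has Gaussian decay as $y\to\infty$, locally
uniformly in $z$. All solutions that are not multiples of $U_z$ are
unbounded as $y\to\infty$.

Any family of solutions that is differentiable in $z$ satisfies
\begin{equation}\label{green}
 \big(U\,\partial_zU'-U'\,\partial_zU\big)'=-2U^2 .
\end{equation}
Hence, for real $z$ with $U_z(y_0)\ne0$,
\begin{equation}\label{weyl}
 \partial_z\frac{U_z'}{U_z}(y_0)
 =\frac{2}{U_z(y_0)^2}\int_{y_0}^\infty U_z^2\,dy>0 .
\end{equation}

\begin{proposition}\label{well}
Let $u_m(\cdot,z)$ be nonzero solutions of $u''=V_mu$ on
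$\mathcal J\cap\{y\le Y_m\}$, where $Y_m\to\infty$. Assume that:
\begin{itemize}
\item[i.] $V_m$ converges to the coefficient in (\ref{osc}), uniformly
on compact subsets of $\mathcal J\times B$.
\item[ii.] $\Re V_m\ge0$ on $[Y,Y_m]$ for some fixed $Y>0$, and
$\Re(\bar u_mu_m')\le0$ at $Y_m$.
\item[iii.] $y_0\in\mathcal J$ and $U_z(y_0)\neq0$ for all $z\in B$.
\end{itemize}
Then $|u_m|$ is nonincreasing on $[Y,Y_m]$, and
$u_m'/u_m\to U_z'/U_z$ at $y_0$, uniformly on $B$. Moreover, for large
$m$, the ratio of $|u_m(y_0)|$ to $N_m:=|u_m(Y)|+|u_m'(Y)|$ lies
between two positive constants.
\end{proposition}

\begin{proof}
On $[Y,Y_m]$ the derivative of $\Re(\bar u_mu_m')$ is
$|u_m'|^2+\Re V_m|u_m|^2\ge0$. So $\Re(\bar u_mu_m')\le0$ there, which
is the first claim. Let $z_m\to z$ in $B$. Every subsequence of
$u_m(\cdot,z_m)/N_m$ has a further subsequence that converges in
$C^1_{\rm loc}(\mathcal J)$ to a nonzero solution of (\ref{osc}). The
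limit is bounded on $[Y,\infty)$, hence it is a multiple of $U_z$. The
other claims follow, because $B$ is compact.
\end{proof}

Modes will be zeros of a holomorphic function whose imaginary part on
the real axis is proportional to $iW$. The following remark converts
this information into a growth rate, however small $iW$ may be
compared with the size of the wave.

\begin{proposition}\label{zero}
Let $F_m$ be holomorphic functions that converge to $F$ uniformly on
$B$, with $F(z_*)=0$ and $F'(z_*)>0$. Then, for large $m$, $F_m$ has a
zero $z_m$ such that $z_m\to z_*$ and
$$
 \Im F_m(\Re z_m)=-\big(F'(z_*)+o(1)\big)\Im z_m .
$$
\end{proposition}

\begin{proof}
The zeros exist by Hurwitz' theorem. Take imaginary parts in
$$
 0=F_m(\Re z_m)+i\Im z_m\int_0^1F_m'(\Re z_m+it\Im z_m)\,dt
$$
and note that the integral tends to $F'(z_*)$.
\end{proof}

\section{Instability of Kerr--AdS black holes}

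Let $k=1$. When $\Omega<1$ the field $X$ is timelike outside the
horizon. In that regime Holzegel and Warnick \cite{HW} studied the
boundedness of scalar fields, and Graf and Holzegel \cite{GH} proved
mode stability for the Teukolsky equations with $s=2$, under an
additional smallness condition on $a$. For all subextremal parameters,
\cite{GH} also excludes real modes with $\omega\ne m\Omega$. Scalar
waves trapped near the conformal boundary were constructed in
\cite{HS,Gannot}.

When $\Omega>1$, Dold \cite{Dold} adjusts the parameters so that a
scalar mode with $\omega=m\Omega$ exists, and then perturbs them. This
gives a growing mode on some black hole for each mass above the
Breitenlohner--Freedman bound, and for some masses on each black hole.
We keep all parameters fixed and take $m$ large. This limit appears in
the WKB analysis of higher dimensional black holes by Kunduri, Lucietti
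and Reall \cite{KLR}.

\begin{theorem}\label{ads}
Consider a subextremal Kerr--AdS black hole with $\Omega\ne1$. Take
either $s\in\{1,2\}$, condition (B1) and $z_*=1$, or $s=0$, any
$\nu>-1$, condition (B2) and $z_*=\nu+\frac32$. For every sufficiently
large $m$ there is a mode with azimuthal number $m$ whose frequency
$\omega_m$ has the following properties:
\begin{itemize}
\item[1.] $\omega_m=m+z_*+o(1)$.
\item[2.] $\Im\omega_m$ is nonzero and has the sign of $\Omega-1$.
\item[3.] $|\Im\omega_m|=e^{-2mI+o(m)}$, where
$$
 I=(1-a^2)\int_{r_0}^\infty\frac{\sqrt{r(r-r_0)}}{\Delta}\,dr,
 \qquad r_0=\frac{2M}{(1+a)^2}.
$$
\end{itemize}
In particular, there are infinitely many growing modes whenever the
Hawking--Reall bound is violated.
\end{theorem}

\begin{proof}
Put $\omega=m+z$, with $z$ in a small closed disc $B$ centered at
$z_*$.

\smallskip
{\it The angular eigenvalue.} We claim that (\ref{ang}) has a regular
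solution for a value $\Lambda=\Lambda_m(z)$ that is holomorphic in $z$,
is real for real $z$, and satisfies
\begin{equation}\label{Lam}
 \Lambda=m^2(1-a)^2+m\big(\Xi-2a(1-a)z\big)+O(\sqrt m).
\end{equation}
We have $h=m(1-a)(1+ac^2)-az(1-c^2)$ and $(1+ac^2)^2=Q+(1+a)^2c^2$. So
the operator in (\ref{ang}) equals
$$
 m^2(1-a)^2-2ma(1-a)z+A+R,\qquad
 A=-\partial_cQ\,\partial_c+\frac{m^2\Xi^2c^2}{Q},
$$
where the function $R$ is polynomial in $z$, is real for real $z$, and
obeys
\begin{equation}\label{R}
 |R|\le C\,\frac{1+m|c|}{Q}\le\frac{C}{\sqrt m}\Big(m+\frac{m^2c^2}Q\Big).
\end{equation}

We realize $A$ in $L^2(-1,1)$ by its Friedrichs extension. Its spectrum
is discrete, and its eigenfunctions vanish like $(1-c^2)^{m/2}$ at the
endpoints. Moreover
$$
 A=m\Xi+\cA^*\cA,\qquad \cA=\sqrt Q\,\partial_c+\frac{m\Xi c}{\sqrt Q}.
$$
Thus the lowest eigenvalue is $m\Xi$. It is simple, with eigenfunction
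$\exp(-m\Xi\int c/Q)$. If $S$ is an eigenfunction with a higher
eigenvalue $m\Xi+e$, and $G=\cA S$, then an integration by parts and
the inequality $cQ'\le0$ give
$$
 e\|G\|^2=\|\cA^*G\|^2\ge m\Xi\int_{-1}^1\Big(1-\frac{cQ'}Q\Big)|G|^2dc
 \ge m\Xi\,\|G\|^2 .
$$
So the rest of the spectrum lies in $[2m\Xi,\infty)$.

By (\ref{R}), $\|A^{-1/2}RA^{-1/2}\|=O(m^{-1/2})$. The Neumann series
for the resolvent of the form sum $A+tR$, $0\le t\le1$, therefore
converges on a circle of center $m\Xi$ and radius $C\sqrt m$, if $C$ is
large. Hence $A+R$ has exactly one eigenvalue inside this circle, and
it is simple. It is holomorphic in $z$ and real for real $z$. Its
eigenfunction lies in $L^2$, so it has the larger exponent at $c=\pm1$
and is regular. This proves the claim.

\smallskip
{\it The radial equation.} We have $K=m(1-a)(r^2-a)+z(r^2+a^2)$. Thus
(H1) holds with
$$
 \kappa=(1-a)(r^2-a),\qquad\lambda=(1-a)^2,\qquad
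 \kappa(r_+)=(r_+^2+a^2)(1-\Omega)\ne0 .
$$
Since $\Delta-(r^2-a)^2=(1+a)^2r^2-2Mr$, (H2) holds with the $r_0$ of
the statement. Introduce
$$
 x=\frac1r,\qquad D=x^4\Delta=1+(1+a^2)x^2-2Mx^3+a^2x^4,\qquad
 u_j=\frac{\sqrt D}{x}\,P_j .
$$
Equation (\ref{rad}) becomes $\partial_x^2u_j=Vu_j$, with
$$
 V=\frac{x^4}{D^2}\Big[\Lambda\Delta-K^2+ij(K\Delta'-2K'\Delta)
 +(j^2-1)\Big(\frac{\Delta'^2}4-\frac{\Delta\Delta''}3\Big)\Big]
 +\frac b{x^2D},
$$
where primes denote derivatives in $r$. The polynomial
$K\Delta'-2K'\Delta$ has degree at most $3$, and
$\Delta'^2/4-\Delta\Delta''/3$ has degree at most $4$. Therefore
\begin{equation}\label{V}
 V=m^2\,\frac{\Xi^2x^2(1-r_0x)}{D^2}+m\,\frac{G_m(x,z)}{D^2}+\frac b{x^2},
\end{equation}
where $G_m$ is a polynomial in $x$ of bounded degree with bounded
coefficients. By (\ref{Lam}),
$$
 G_m(0,z)=\frac{\Lambda-(\omega-am)^2+O(1)}m=\Xi\,(1-2z)+O(m^{-1/2}).
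$$
In the variable $y=\sqrt{m\Xi}\,x$ the coefficient of the equation is
$V_m=V/(m\Xi)$, and
\begin{equation}\label{conv}
 V_m-b\,y^{-2}\longrightarrow y^2+1-2z
\end{equation}
with all derivatives, uniformly for bounded $y\ge0$.

Let $u_j$ correspond to an ingoing solution. Fix $x_2\le1/(2r_0)$ and
put $Y_m=\sqrt{m\Xi}\,x_2$. By (\ref{V}), $\Re V_m\ge0$ on $[Y,Y_m]$ if
$Y$ is a large constant. By Proposition \ref{barrier} with $r_2=1/x_2$,
$\Re(\bar u_j\partial_yu_j)<0$ at $Y_m$. So hypotheses i. and ii. of
Proposition \ref{well} hold, with $b_0=b$.

From now on $P_{-s}$ is the normalized ingoing solution and
$P_s=TP_{-s}$, which is nonzero by (\ref{lead}). For real $z$ the
definition of $W$ gives
\begin{equation}\label{Wy}
 \bar u_{-s}\,\partial_yu_s-u_s\,\partial_y\bar u_{-s}=-\frac W{\sqrt{m\Xi}} .
\end{equation}

\smallskip
{\it Spins 1 and 2.} Here $b=0$, and $U_1$ is a multiple of
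$e^{-y^2/2}$. We take $B$ so small that $U_z(0)\ne0$ on $B$. By
Proposition \ref{well}, $u_{\pm s}(0)\ne0$ for large $m$, and
$$
 F_m(z):=\Big(\frac{\partial_yu_s}{u_s}
 +\frac{\partial_yu_{-s}}{u_{-s}}\Big)\Big|_{y=0}
 \longrightarrow F(z):=2\,\frac{U_z'(0)}{U_z(0)}
$$
uniformly on $B$. We have $F(1)=0$, and $F'(1)>0$ by (\ref{weyl}).
Since $D=1+O(x^2)$, condition (B1) says that $u_s=u_{-s}$ and
$\partial_yu_s=-\partial_yu_{-s}$ at $y=0$. Thus every zero of $F_m$
gives a mode, after $P_s$ is multiplied by a nonzero constant.

To use (\ref{Wy}) we need the phase of $u_s\bar u_{-s}$ at $y=0$. We
have $i\cD=x^2L$ with
$$
 L=-i\partial_x+\frac{x^2K}D .
$$
The identity $(x^2\partial_x)^nx^{1-n}=x^{n+1}\partial_x^n$ is checked
on powers of $x$. It remains true with $L$ in place of $\partial_x$,
because $L$ is conjugate to $-i\partial_x$ by a multiplication
operator. Hence
$$
 u_s=D^{(s+1)/2}L^{2s}\big(D^{(s-1)/2}u_{-s}\big).
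$$
At $x=0$ the function $x^2K/D$ equals $m(1-a)+z$, and its derivatives
are $O(m)$. The ratio $\partial_yu_{-s}/u_{-s}$ is bounded there. By
the differential equation and (\ref{conv}), it follows that
$\partial_x^nu_{-s}(0)=O(m^{n/2})\,u_{-s}(0)$ for each $n$. Therefore
$$
 u_s(0)=m^{2s}(1-a)^{2s}\big(1+O(m^{-1/2})\big)\,u_{-s}(0).
$$
We divide (\ref{Wy}) by $u_s\bar u_{-s}$ at $y=0$ and take imaginary
parts. Since $iW$ is real, we obtain, for real $z$,
\begin{equation}\label{Im12}
 \Im F_m(z)=\frac{iW}{\sqrt{m\Xi}}\,\Re\frac1{u_s(0)\bar u_{-s}(0)}
 =\frac{iW\,(1+o(1))}{\sqrt{m\Xi}\;m^{2s}(1-a)^{2s}\,|u_{-s}(0)|^2}.
\end{equation}

\smallskip
{\it Spin 0.} The solutions that satisfy (B2) are the multiples of
$v_m=y^{\nu+1/2}g$, where
$$
 g(y)=1+\int_0^yt^{-1-2\nu}\int_0^t\tau^{1+2\nu}
 \big(V_m(\tau)-b\,\tau^{-2}\big)g(\tau)\,d\tau\,dt .
$$
Since $\nu>-1$, this Volterra equation is solved by iteration. Its
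solution is holomorphic in $z$, is real for real $z$, and satisfies
$g'=O(y)$. By (\ref{conv}) it converges in $C^1[0,1]$, so $v_m$ tends
to the corresponding solution $v$ of (\ref{osc}). At
$z_*=\nu+\frac32$ we have $v=y^{\nu+1/2}e^{-y^2/2}$, which is a
multiple of $U_{z_*}$. For $B$ small, Proposition \ref{well} gives
$$
 F_m(z):=\Big(\frac{\partial_yu_0}{u_0}-\frac{v_m'}{v_m}\Big)\Big|_{y=1}
 \longrightarrow F(z):=\Big(\frac{U_z'}{U_z}-\frac{v'}v\Big)\Big|_{y=1}
$$
uniformly on $B$. Zeros of $F_m$ give modes, and $F(z_*)=0$. We
integrate (\ref{green}) for $v$ over $(0,1)$. The boundary term is
$O(y^{2+2\nu})$ as $y\to0$, so it vanishes. Together with (\ref{weyl})
this gives $F'(z_*)=2v(1)^{-2}\int_0^\infty v^2dy>0$. For real $z$,
(\ref{Wy}) gives
\begin{equation}\label{Im0}
 \Im F_m(z)=\frac{iW}{2\sqrt{m\Xi}\;|u_0|^2}\Big|_{y=1}.
\end{equation}

\smallskip
The three statements now follow.

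1. In each case Proposition \ref{zero} provides a zero $z_m\to z_*$ of
$F_m$. We set $\omega_m=m+z_m$.

2. By Proposition \ref{zero}, (\ref{Im12}) and (\ref{Im0}), $\Im z_m$
has the sign of $-iW$, evaluated at $z=\Re z_m$. By Theorem \ref{flux}
this is the sign of $m\Omega-m-\Re z_m$. For large $m$ it is the sign
of $\Omega-1$.

3. By (\ref{W}), $|W|$ is comparable to $m^{2s+1}$. The same formulas
and Proposition \ref{well} then give
$$
 \log|\Im z_m|=-2\log N_m+O(\log m),
$$
where $N_m$ refers to $u_{-s}$ at $z=\Re z_m$. Let $n_m$ be the value
of $|u_{-s}|$ at $x=x_2$. Monotonicity gives $N_m\ge n_m$. For large
$m$ we have $|V|\le Cm^2x_2^2$ on $Y/\sqrt{m\Xi}\le x\le x_2$, with $C$
independent of $x_2$, and $|\partial_xu_{-s}|=O(m)\,n_m$ at $x_2$. So
Gronwall's inequality gives $\log N_m\le\log n_m+Cmx_2^2+O(\log m)$. By
Proposition \ref{barrier},
$m^{-1}\log n_m\to\int_{r_0}^{1/x_2}p\,\Delta^{-1}dr$. Letting
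$x_2\to0$ we obtain $m^{-1}\log N_m\to I$.
\end{proof}

\begin{remark}
For $s=2$, Theorem \ref{ads} concerns the Teukolsky system with the
boundary conditions of \cite{GH}, which is the setting in which mode
stability has been proved below the threshold. The passage from
Teukolsky modes to perturbations of the metric is studied in
\cite{DS}; we do not carry it out here.
\end{remark}

\section{Instability of Kerr black holes for every mass of the field}

Let $k=0$ and $s=0$. The growing modes of \cite{SR} bifurcate from
bound states with $\omega=m\Omega$, and such states require
$\mu>|m|\Omega$. That construction therefore does not reach light
fields. We use instead the large $m$ regime of the WKB computation of
Zouros and Eardley \cite{ZE}. The wave is concentrated on a Kepler
orbit of radius $m^2/(M\mu^2)$, where its frequency is close to $\mu$
and its moving energy is negative.

\begin{theorem}\label{kerr}
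Let $0<a<M$ and $\mu>0$. For every sufficiently large $m$, the equation
$\Box\psi=\mu^2\psi$ on the Kerr spacetime has a growing mode with
azimuthal number $m$ that decays exponentially at infinity. Its
frequency satisfies
$$
 \omega_m^2=\mu^2-\frac{M^2\mu^4}{(m+1+o(1))^2}.
$$
\end{theorem}

\begin{proof}
Put $\gamma=M\mu^2$ and $\omega=(\mu^2-\gamma^2/(m+z)^2)^{1/2}$, with
$\Re\omega>0$ and $z$ in a small closed disc $B$ centered at $z_*=1$.
For large $m$, $\omega$ is real for real $z$, and $\Im\omega$ has the
sign of $\Im z$.

The operator in (\ref{ang}) is the sum of the associated Legendre
operator of order $m$, the constant $-2am\omega$, and a uniformly
bounded function. The first two eigenvalues of the Legendre operator
are $m(m+1)$ and $(m+1)(m+2)$. Hence there is an eigenvalue
$$
 \Lambda=m^2+m-2am\omega+O(1),
$$
holomorphic in $z$ and real for real $z$, with a regular eigenfunction.
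Hypotheses (H1) and (H2) hold with $\kappa=-a$, $\lambda=1$ and
$r_0=2M$.

The function $u=\sqrt\Delta\,P_0$ satisfies $\partial_r^2u=Vu$, where
\begin{align*}
 \Delta^2V&=\big(\Lambda-\tfrac13+\mu^2r^2\big)\Delta-K^2+a^2-M^2\\
 &=\frac{\gamma^2r^4}{(m+z)^2}-2\gamma r^3+\big(m^2+m+O(1)\big)r^2+O(m^2r).
\end{align*}
Set $r=m^2\tau/\gamma$ and $y=\sqrt m\,(\tau-1)$. Then
$\partial_y^2u=V_mu$ with
$$
 V_m=\frac{r^4}{\Delta^2}\Big[m\Big(1-\frac1\tau\Big)^2+\frac1{\tau^2}-2z
 +O\Big(\frac{1+\tau^{-2}}m\Big)+O\Big(\frac m{\tau^2r}\Big)\Big].
$$
Thus $V_m\to y^2+1-2z$, locally uniformly in $y\in\mathbb R$.

Moreover, if $r_2$ and $Y$ are large constants, then $\Re V_m\ge0$
wherever $r\ge r_2$ and $|y|\ge Y$. Indeed, for $\tau\le\frac12$ the
first term in the bracket is at least $m/(4\tau^2)$, and it dominates
the others when $r_2$ and $m$ are large. For $\tau\ge\frac12$ the other
terms are bounded, while the first is at least $\frac14\min(y^2,m)$.

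Let $u$ correspond to the normalized ingoing solution. By Proposition
\ref{barrier}, $\Re(\bar u\,\partial_yu)>0$ at $r_2$. So Proposition
\ref{well} applies to $y\mapsto u(-y)$, with $b_0=0$ and $y_0=0$.

As $r\to\infty$, the rational function $V$ tends to $\gamma^2/(m+z)^2$,
which has positive real part. By the theory of irregular singular
points, there is a nonzero solution $v$ that decays exponentially
together with its derivative, is holomorphic in $z$, and is real for
real $z$. For $y\ge Y$ the function $\Re(\bar v\,\partial_yv)$ is
nondecreasing and tends to zero, so it is nonpositive. Proposition
\ref{well} therefore applies to $v$ as well, and
$$
 F_m(z):=\Big(\frac{\partial_yv}v-\frac{\partial_yu}u\Big)\Big|_{y=0}
 \longrightarrow 2\,\frac{U_z'(0)}{U_z(0)}
$$
uniformly on $B$. As before, the limit vanishes at $z=1$ with positive
derivative, and the zeros of $F_m$ give modes. For real $z$ we have
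$2i\Im(\bar u\,\partial_ru)=W$, and hence
$$
 \Im F_m(z)=\frac{m^{3/2}}{\gamma}\,\frac{iW}{2|u|^2}\Big|_{y=0}.
$$
This is negative by Theorem \ref{flux}, because $\omega<\mu<m\Omega$
for large $m$. Proposition \ref{zero} gives a zero $z_m\to1$ with
$\Im z_m>0$.
\end{proof}

Some questions are left open. Extremal black holes are excluded,
because their horizon is an irregular singular point of (\ref{rad}). So
is the borderline case $\Omega=1$ of Kerr--AdS, in which the turning
point $r_0$ reaches the horizon. Our estimates do not say how large $m$
must be, and in particular they do not identify the fastest growing
mode. Finally, the results are linear, and do not address the outcome
of the instability under the full Einstein equations.

\end{document}
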